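\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\A}{\mathbb A}\newcommand{\Qb}{\overline{\Q}}
\newcommand{\dg}{[F:\Q]}\newcommand{\nn}{\mathsf n}\newcommand{\LL}{\mathsf L}
\newcommand{\cS}{\mathcal S}\newcommand{\cP}{\mathcal P}\newcommand{\cE}{\mathcal E}
\newcommand{\fM}{\mathfrak M}\newcommand{\fp}{\mathfrak p}\newcommand{\hh}{\mathrm h}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\UU}{\mathrm U}\newcommand{\Log}{\mathrm{Log}}
\newcommand{\Ad}{\mathrm{Ad}}\newcommand{\As}{\mathrm{As}}\newcommand{\one}{\mathbf 1_{\mathrm{ell}}}
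\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\str}{str}\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\hgt}{ht}

\title{Diagonal cycles on unitary Shimura varieties and the adjoint $L$-function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the arithmetic intersection of the diagonal, a Hecke correspondence and the Hodge bundle for compact unitary Shimura varieties of any rank, signature and level over a totally real field $F\neq\Q$. Under local conditions at two split places, and modulo algebraic multiples of logarithms of primes, it is a sum of logarithmic derivatives of adjoint $L$-functions, multiplied by the Dynkin index of the Hodge cocharacter. To this precision, we obtain the formula that Chen, Lu and Zhang conjectured for signature $(n-1,1)$ and treated for $n=2$, together with the extension to all signatures predicted by Wang.
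\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

The averaged Colmez formula \cite{AGHM,YZ} expresses heights of CM points through logarithmic derivatives of Artin $L$-functions. Chen, Lu and Zhang \cite{CLZ} have proposed a non-abelian counterpart. By the Lefschetz formula, the intersection number of the diagonal of a Shimura variety with a Hecke correspondence is a sum of traces over automorphic representations. They conjecture that the \emph{arithmetic} intersection of these two cycles with the Hodge bundle is the same sum, with each trace weighted by the logarithmic derivative of the adjoint $L$-function. As reported in \cite[\S1.2.3]{Wa}, the conjecture is formulated for $\UU(n-1,1)$ and $\mathrm{SO}(n-2,2)$, and is proved for $\UU(1,1)$ under further hypotheses. We know of no result in higher rank.

Over function fields, Wang \cite{Wa} has proved such a formula for unramified shtukas of every split almost simple group. His formula contains a new factor, the Dynkin index $\epsilon_\mu$, and he predicts that this factor appears for all Shimura varieties. His proof rests on the geometric Langlands correspondence and does not carry over to number fields.

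In this article we prove the number field formula, including the factor $\epsilon_\mu$, for compact unitary Shimura varieties of every rank and signature. We impose local conditions at two split places, and we work modulo logarithms of primes.

\subsection{Main result}

Let $E/F$ be a CM extension with $F\ne\Q$, and let $\eta$ be its quadratic character. Let $V$ be an anisotropic Hermitian space of dimension $n\geq2$, with signature $(p_v,q_v)$ at the real place $v$, and put $G=\UU(V)$. Fix a neat level $K=\prod K_v\subset G(\A_f)$. The Shimura variety $X$ of level $K$ is smooth and projective over a number field $k$ (see \S\ref{ss:model}). We assume that its dimension $d=\sum p_vq_v$ is positive. Let $\omega\in\mathrm{Pic}(X)_\Q$ be the $n$-th root of the canonical bundle, with its Hodge metric.

The representation $V_\mu=\boxtimes_v\wedge^{p_v}\CC^n$ attached to the Hodge cocharacter has dimension and Dynkin index
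\begin{equation}\label{eq:eps}
\dim V_\mu=\prod_v\binom n{p_v},\qquad
\epsilon_\mu=\sum_v\binom{n-2}{p_v-1}\prod_{v'\neq v}\binom n{p_{v'}}=\frac{d\,\dim V_\mu}{n(n-1)}.
\end{equation}
If $V$ is indefinite at a single place, with signature $(p,q)$ there, then $\epsilon_\mu=\binom{n-2}{p-1}$, as in \cite[Table~1]{Wa}.

\subsubsection{Intersection numbers}

Let $\Log\subset\CC$ be the $\Qb$-span of the logarithms of prime numbers. We write $\equiv$ for congruence modulo $\Log$.

A function $f\in C_c^\infty(K\backslash G(\A_f)/K,\Qb)$ defines a Hecke correspondence $T_f$ on $X\times X$, and the unit element gives the diagonal $\Delta$. Let $\widehat T_f$ be $T_f$ together with the Green current that has harmonic curvature and zero harmonic projection. We study
\[
I(f)=\bigl\langle\widehat T_f\cdot\widehat\Delta\cdot\widehat c_1(\omega)\bigr\rangle
:=\frac1{[k:\Q]}\,\widehat{\deg}\bigl(\widehat T_f\cdot\widehat\Delta\cdot\mathrm{pr}_1^*\widehat c_1(\omega)\bigr)\in\CC/\Log .
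\]
The product is that of Gillet and Soul\'e \cite{GS} on the generic fiber. The intersection number computed on any regular projective model, with any extension of the cycles, represents this class.

\begin{defn}
The function $f$ is \emph{admissible} if there are two distinct finite places $v_0,v_1$, split in $E$, such that $f$ is a sum of tensors $\otimes f_v$ with the following properties:
\begin{itemize}
\item $f_{v_0}$ is cuspidal, that is, it lies in the supercuspidal part of the Hecke algebra of $\GL_n(F_{v_0})$;
\item $f_{v_1}$ is supported on regular semisimple elements.
\end{itemize}
\end{defn}

\subsubsection{The arithmetic Lefschetz formula}

Let $\cP$ be the set of cuspidal representations $\Pi$ of $\GL_n(\A_E)$ that are cohomological for the trivial coefficient system and whose Asai $L$-function $L^S(s,\Pi,\As^{(-1)^{n-1}})$ has a pole at $s=1$. Put
\[
L(s,\Pi,\Ad)=L^S(s,\Pi,\As^{(-1)^n})/L^S(s,\eta).
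\]
This is the $L$-function of degree $n^2-1$ attached to the adjoint representation of the $L$-group of $G$ on $\mathfrak{sl}_n$. It is holomorphic and nonzero at $s=1$. Modulo $\Log$, its logarithmic derivative there does not depend on the finite set $S$.

Let $H^*[\Pi]\subset H^*(X(\CC),\CC)$ be the subspace on which the spherical Hecke algebras at almost all split places act as they do on $\Pi$. Put
\[
t_\Pi(f)=\frac1{\dim V_\mu}\sum_i(-1)^i\tr\bigl(T_f\mid H^i[\Pi]\bigr).
\]

\begin{thm}\label{thm:main}
There is a real constant $c_n$, depending only on $n$, such that for all $E/F$, $V$, $K$ as above and every admissible $f$,
\[
\bigl\langle\widehat T_f\cdot\widehat\Delta\cdot\widehat c_1(\omega)\bigr\rangle
\equiv\epsilon_\mu\sum_{\Pi\in\cP}t_\Pi(f)\left(\frac1{\dg}\,\frac{L'(1,\Pi,\Ad)}{L(1,\Pi,\Ad)}+c_n\right).
\]
\end{thm}

Isolating one representation gives the analogue of the main theorem of \cite{Wa} with one leg.

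\begin{cor}\label{cor:main}
Suppose that $K_{v_1}$ is an Iwahori subgroup at a split place $v_1$. Let $\pi$ be an automorphic representation of $G$ that contributes to $H^*(X(\CC),\CC)$, is supercuspidal at a split place $v_0\neq v_1$, and has base change $\Pi\in\cP$. Let $H^*[\pi]$ be the $\pi$-isotypic part for the Hecke algebra away from $v_1$. Then the projector onto $H^*[\pi]$ is induced by an admissible Hecke correspondence $\Delta_\pi$, with transpose $\Delta_{\pi^\vee}$, such that
\[
\bigl\langle\widehat\Delta_\pi\cdot\widehat\Delta_{\pi^\vee}\cdot\widehat c_1(\omega)\bigr\rangle
\equiv\epsilon_\mu\,\frac{\chi(H^*[\pi])}{\dim V_\mu}\left(\frac1{\dg}\,\frac{L'(1,\Pi,\Ad)}{L(1,\Pi,\Ad)}+c_n\right),
\]
where $\chi$ denotes the Euler characteristic.
\end{cor}

\begin{remark}
Rescaling the metric of $\omega$ changes $I(f)$ by a multiple of the Lefschetz number of $T_f$. Hence $c_n$ disappears for a normalization of the metric that depends only on $n$ and $d$. Formula \eqref{eq:cn} expresses $c_n$ through one archimedean zeta integral, which we do not evaluate.
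\end{remark}

\begin{remark}
The theorem shows that $I(f)$ depends only on the cohomology class of $T_f$, as the conjectures of Beilinson and Bloch suggest.
\end{remark}

\begin{remark}
We do not determine the coefficients of the logarithms of primes, so the conjecture of \cite{CLZ} remains open as an identity on integral models. Our treatment of the Green currents is exact (Proposition~\ref{prop:green}). What remains is a comparison at the finite places.
\end{remark}

\subsection{Strategy}

The number $I(f)$ is the height of the fixed points of $T_f$ plus an integral of a Green current. The fixed points are CM points, and the averaged Colmez formula turns their total height into logarithmic derivatives of quadratic Hecke $L$-functions. The same quantities occur in the derivative of a relative trace formula on $\GL_n(\A_E)$, whose spectral side contains $L(s,\Pi,\Ad)$. The difficulty is the Green current, which involves the entire spectrum of the Laplacian of $X$.

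We use a family $J_R(s)$ of relative traces, obtained by smoothing a modular symbol at scale $R$. Only the CM terms survive as $R\to0$, and only cohomological representations survive as $R\to\infty$ (\S\ref{s:rtf}). The variation of $J_R'(1)$ between these two limits is the Green integral divided by $\epsilon_\mu/\dg$ (\S\ref{s:int}).

This last statement comes from an identity of archimedean orbital integrals (Theorem~\ref{thm:arch}), which is the main new ingredient. On the compact torus, both sides of that identity degenerate to the Calogero--Moser potential. On the unitary side each root is counted $\binom{n-2}{p-1}$ times, and this is the source of the Dynkin index. A rigidity lemma shows that the degeneration determines both sides on every torus.

Several ideas come from earlier work. The approach of \cite{CLZ} is also a relative trace formula. We have not seen its details and claim no priority for the one used here, which combines those of Jacquet--Zagier \cite{JZ} and Flicker \cite{Fl1}. Our local conditions are modelled on \cite{Zh1}. Xiao \cite{Xi} related the Jacquet--Rallis transfer to stable orbital integrals. Mihatsch, Sankaran and Yang \cite{MSY} built archimedean test functions from Kudla--Millson forms, and \cite{PG} compares Green currents with Jacquet--Rallis orbital integrals for $\UU(2)\times\UU(3)$. Lemma~\ref{lem:radial} is the radial part computation familiar from \cite{EG}, and the vanishing argument in Lemma~\ref{lem:unitary} is that of Moscovici and Stanton \cite{MS}. Guo and Zhao \cite{GZ} express heights of special points through Colmez's height function in general.

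\subsection{Notations}

Put $H=\GL_{n,F}$, $G'=\mathrm{Res}_{E/F}\GL_n$ and $N=n(n-1)/2$. The map $g\mapsto x=g^{-1}\bar g$ identifies $H\backslash G'$ with $\cS=\{x\in G':x\bar x=1\}$. Elements of $F^n$ are row vectors, and $\eta(h)$ means $\eta(\det h)$. We fix $\iota\in E^\times$ with $\bar\iota=-\iota$. For a matrix with eigenvalues $x_i$, put $D=\prod_{i<j}(x_i-x_j)$.

Vector spaces and \'etale algebras over local fields carry self-dual measures. The measure on $G(F_v)$ gives $K_v$ volume $1$. On $H(F_v)$ we use the same measure when $v$ is split, and we give $H(\mathcal O_v)$ volume $1$ at the other finite places.

We write $\str$ for supertrace, $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$, and $\ell(\cdot)=L'(1,\cdot)/L(1,\cdot)$. All $L$-functions are taken without archimedean factors.

\section{Mirabolic orbital integrals}\label{s:orb}

In this section we introduce the orbital integrals of our relative trace formula and compare their values at $s=1$ with stable orbital integrals. Here $F$ denotes a completion of the totally real field and $E$ the corresponding quadratic algebra. The algebraic definitions also apply globally.

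\subsection{Definitions}

Let $a$ be a separable monic polynomial of degree $n$ over $E$ that is conjugate self-reciprocal. We call such polynomials \emph{regular}. The algebra $E_a=E[z]/(a)$ has an involution extending that of $E$, with $\bar z=z^{-1}$. Let $F_a$ be its fixed algebra, $T_a$ the torus of norm one elements, and $\eta_a=\eta\circ\Nm_{F_a/F}$.

For $\xi\in F_a^\times$, let $V_\xi$ be $E_a$ with the form $\tr_{E_a/E}(\xi y\bar y')$, and let $\gamma_\xi\in\UU(V_\xi)$ be multiplication by $z$. The conjugacy classes in $\UU(V)$ with characteristic polynomial $a$ are the classes of the $\gamma_\xi$, for $\xi\in F_a^\times/\Nm E_a^\times$ with $V_\xi\cong V$. Let $SO(a,f)$ be the sum of the orbital integrals of $f$ over these classes. We give $T_a$ the quotient $dt$ of the measure $dy/|y|$ on $E_a^\times$ by the measure $d\xi/|\xi|$ on $F_a^\times$. For $F=\R$ we divide $dt$ by $(2\pi)^n$, so that the compact torus has volume $1$.

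A \emph{test function} is a finite sum $\phi(g,u)=\sum\phi_i(g)\Phi_i(u)$ on $G'(F)\times F^n$. Each $\Phi_i$ is a Schwartz function. Each $\phi_i$ is smooth, has compact support modulo $H(F)$, and satisfies $\phi_i(hg)=\eta(h)^{n-1}\phi_i(g)$. After a twist by a character of $\det g$, test functions become functions on $\cS\times F^n$, so we can also speak of Schwartz test functions. In the unramified case, the \emph{basic} test function is supported over the integral points of $\cS\times F^n$ and equals $1$ on $G'(\mathcal O)\times\mathcal O^n$.

With $x=g^{-1}\bar g$, put
\[
P(g,u)=\iota^N(\det g)^{n-1}\det(u,ux,\dots,ux^{n-1}).
\]
This lies in $F$, and $P(h'gh,uh)=(\det h')^{n-1}(\det h)^nP(g,u)$. Thus $\tilde\phi(x,u)=\eta(P(g,u))\phi(g,u)$ is well defined where $P\neq0$.

If $x$ has regular characteristic polynomial $a$, then $F^n$ is free of rank one over $F_a$, and $P\ne0$ exactly when $u$ is a generator. We then call $(x,u)$ \emph{cyclic}. The cyclic pairs over $a$ form a single free $H(F)$-orbit. Let $\kappa(x,u)$ be the modulus of the map $F_a\to F^n$, $t\mapsto ut$, and define
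\[
O(a,\phi,s)=\kappa(x,u)^s\int_{H(F)}\tilde\phi(h^{-1}xh,uh)\,|\det h|^s\,dh .
\]
This is an integral of Tate integrals for $(F_a,\eta_a)$ over a compact subset of $F_a^\times\backslash H(F)$, so it converges absolutely for $\Re s>0$. For unramified data it equals $L(s,\eta_a)$. If $F$ is non-archimedean with residue cardinality $q$ and $\phi$ is $\Qb$-valued, it lies in $\Qb(q^{-s/2})$. In that case
\begin{equation}\label{eq:alg}
O(a,\phi,1)\in\Qb,\qquad\partial_sO(a,\phi,1)\in\Log .
\end{equation}

\subsection{Transfer}

We say that $\phi$ \emph{matches} $f$ if $O(a,\phi,1)=SO(a,f)$ for all regular $a$.

\begin{lemma}\label{lem:transfer}
\begin{enumerate}
\item If $F$ is non-archimedean, every $\Qb$-valued $f$ is matched by a $\Qb$-valued $\phi$. If $E$ is split, any $\phi$ with $\int\phi(x,u)\,du=f(x)$ matches $f$. At almost all places the basic function matches $\mathbf 1_{K_v}$.
\item If $F=\R$, then for $\phi$ in a dense space of Schwartz test functions there are Schwartz functions $f_V$ on the groups $\UU(V)$, one for each signature, with $O(\cdot,\phi,1)=\sum_VSO(\cdot,f_V)$.
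\end{enumerate}
\end{lemma}

\begin{proof}
We use the semi-Lie form of the Jacquet--Rallis transfer. Let $\phi^\sharp(g,u,u^*)$ be a Schwartz test function with an extra column vector variable $u^*$. It is a transfer of the Schwartz functions $f_V^\sharp$ on $\UU(V)\times V$ if
\begin{equation}\label{eq:JR}
\int_{H}\tilde\phi^\sharp(h^{-1}xh,uh,h^{-1}u^*)\,dh=\int_{\UU(V)}f_V^\sharp(h^{-1}\gamma h,h^{-1}y)\,dh
\end{equation}
for all regular semisimple data such that $x$ and $\gamma$ have the same characteristic polynomial and $ux^iu^*=\langle\gamma^iy,y\rangle$ for all $i$. Three facts are known.
\begin{itemize}
\item In the non-archimedean case every family $(f_V^\sharp)$ has a transfer \cite{Zh1}.
\item Over $\R$ the transfers are dense \cite{Xue}. For this fact and the previous one in the present form, see \cite[Theorem~4.3]{BLX}.
\item At almost all places the characteristic functions of the integral points correspond, with $f_V^\sharp=0$ on the space without a self-dual lattice \cite{Yun,Liu,Zh2}.
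\end{itemize}

Put $\phi=\int\phi^\sharp du^*$ and $f_V=\int f_V^\sharp dy$. Fix a cyclic pair $(x,u)$ over $a$. For $\xi\in F_a^\times$, define $u_\xi^*$ by $utu_\xi^*=\tr(t\xi)$ for all $t\in F_a$. Then $(x,u,u^*_\xi)$ corresponds to $(\gamma_\xi,1)$. We integrate \eqref{eq:JR} over $\xi$.

Since $d\xi=\kappa(x,u)\,du_\xi^*$, the left side gives $O(a,\phi,1)$. On the right, write $\xi=\xi_0y\bar y$ with $\xi_0$ fixed in each norm class. Then $(\gamma_\xi,1)\cong(\gamma_{\xi_0},y)$, and $dt\,d\xi=|\xi_0|\,dy$ is the self-dual measure on $V_{\xi_0}$. So the integrals over $\xi$ and over $T_a\subset\UU(V)$ combine to an integral over $V_{\xi_0}$. The right side therefore gives $\sum_VSO(a,f_V)$, up to a fixed power of $2\pi$ when $F=\R$.

This proves (2), and also (1) on taking $f_V^\sharp=f\otimes\Phi$ with $\int\Phi=1$. To make $\phi$ algebraic, compose $\phi^\sharp$ with a $\Qb$-linear projection $\CC\to\Qb$. The assertion for split $E$ follows from the substitution $u'=uth$ in the integral over $t\in F_a^\times$.
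\end{proof}

\subsection{The radial part of the Casimir operator}

Let $F=\R$. The bi-invariant operator $\Omega=\sum E_{ij}E_{ji}$ on $\GL_n$ acts on functions on the real forms $\cS$ and $\UU(p,q)$. It also acts on test functions, through the first variable. Let $\Omega_{\rm rad}$ be its radial part on class functions. This operator kills constants, and $SO(\cdot,\Omega f)=\Omega_{\rm rad}SO(\cdot,f)$ by Harish-Chandra. Put
\[
U=\sum_{i\neq j}\frac1{(1-x_i/x_j)(1-x_j/x_i)} .
\]

\begin{lemma}\label{lem:radial}
We have $O(\cdot,\Omega\phi,s)=\bigl(\Omega_{\rm rad}+s(s-1)U\bigr)O(\cdot,\phi,s)$.
\end{lemma}

\begin{proof}
Use complex eigencoordinates for $x$. Along the regular part of a maximal torus,
\[
\Omega=\Omega_{\rm rad}+\sum_{i\ne j}\frac{\mathrm{ad}E_{ij}\,\mathrm{ad}E_{ji}}{(1-x_i/x_j)(1-x_j/x_i)} .
\]
Apply this to the average $\int\phi(gh,uh)\eta(h)^n|\det h|^sdh$, noting that averaging commutes with $\Omega$. By equivariance, each $\mathrm{ad}E_{ij}$ can be replaced by minus the corresponding vector field in $u$. The product of the two vector fields is $(u_j\partial_j+1)u_i\partial_i$, up to exchanging $i$ and $j$. By equivariance under the centralizer of $x$, each $u_i\partial_i$ acts by $-s$. Finally, $\kappa$ and $\eta(P)$ are locally constant along the torus.
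\end{proof}

\section{The archimedean comparison}\label{s:arch}

In this section $F=\R$ and $E=\CC$. We construct test functions on both sides from Hodge Laplacians and prove the identity between their orbital integrals. We call $a$ \emph{elliptic} if its roots lie on the unit circle, and write $\one$ for the indicator function of this condition.

\subsection{Multipliers}

Let $\fM$ be the algebra of functions $m(\lambda)=\int\rho(t)\cos(t\sqrt\lambda)\,dt$ with $\rho\in C_c^\infty(\R)$ even. By the Paley--Wiener theorem, $\lambda\fM=\{m\in\fM:m(0)=0\}$. Fix $m_1\in\fM$ for which $\rho\geq0$ has support $[-1,1]$ and integral $1$, and put $m_R(\lambda)=m_1(R^2\lambda)$.

Let $\square$ be the Hodge Laplacian of a symmetric space $Y$ of nonpositive curvature. Finite propagation speed \cite{CGT}, applied after rescaling the metric, gives two standard facts.
\begin{enumerate}
\item[(M1)] The kernel of $m_R(\square)$ is smooth and is supported within distance $R$ of the diagonal. Its derivatives of order $i$ are $O(R^{-\dim Y-i})$ for $R\leq1$ and are bounded for $R\geq1$.
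\item[(M2)] As $R\to0$, the rescaled kernel converges smoothly to the Euclidean one, which is scalar with integral $1$. Thus $m_R(\square)$ is a mollifier. In particular, the convergence of $m_R(\square)\delta$ to a current $\delta$ is preserved by pull-backs transverse to the wave front set of $\delta$ \cite[\S8.2]{Ho}.
\end{enumerate}

\subsection{The test functions}

\subsubsection{The unitary side}

Give the symmetric domain of $\UU(p,q)$ the K\"ahler metric defined by the form $\tr(XY)$. Then $\square=-\Omega$ by Kuga's lemma \cite[Chapter~II]{BW}. Let $\LL$ be the Lefschetz operator and $\Lambda$ its adjoint. The operator $m(\square)$ is convolution with a smooth compactly supported function on $\UU(p,q)$ with values in $\mathrm{End}(\wedge^*\fp^*)$. Let $k_m^0$ be the supertrace of this function, and $k^1_m$ the supertrace of its product with $\LL\Lambda$.

\subsubsection{The linear side}

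Let $Y$ be the space of positive Hermitian matrices $y$, on which $G'$ acts by $y\mapsto gy\,{}^t\bar g$. We use the metric defined by $4\Re\tr(XY)$. The Casimir element of this form acts on test functions as $\Omega$.

The real matrices form a totally geodesic submanifold $Y_H$ of codimension $N$, and $H$ acts on its coorientation by $\eta^{n-1}$. Let $\delta$ be the closed current of degree $N$ defined by $Y_H$, and put $\delta_m=m(\square)\delta$. For $u\in\R^n$, consider the closed $n$-form
\[
\cE(u)=e^{-\pi\,uy\,{}^t\!u}\,d(uy)_1\wedge\dots\wedge d(uy)_n
\]
on $Y_H$. It satisfies $h^*\cE(u)=\det(h)\,\cE(uh)$.

The restriction of $g^*\delta_m\wedge\cE(u)$ to $Y_H$ has top degree. Let $\phi_m(g,u)$ be its value at $y=1$, divided by a fixed volume element. Then $\phi_m$ is a test function, and
\begin{equation}\label{eq:form}
O(a,\phi_m,s)=c\,\eta(P(g,u))\,\kappa(x,u)^s\int_{Y_H}g^*\delta_m\wedge\cE(u)\,(\det y)^{(s-1)/2}.
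\end{equation}
We choose the volume element so that $c=\pm\Gamma_\R(2)^{-n}$, with the sign fixed below.

We have $\delta_{\lambda m}=dd^*\delta_m$. Define $\psi_m$ in the same way as $\phi_m$, from the form $\pm\frac12\,g^*d^*\delta_m\wedge\cE(u)\wedge d\log\det y$. All the forms involved are integrable for $\Re s>0$, and $Y_H$ is complete, so Stokes' theorem applies. For the appropriate sign it gives
\begin{equation}\label{eq:stokes}
O(a,\phi_{\lambda m},s)=(s-1)\,O(a,\psi_m,s).
\end{equation}
Kuga's lemma gives $\phi_{\lambda m}=-\Omega\phi_m$ and $\psi_{\lambda m}=-\Omega\psi_m$.

\begin{thm}\label{thm:arch}
Let $a$ be regular and $m\in\fM$.
\begin{enumerate}
\item As $R\to0$, we have $O(a,\phi_{m_R},s)\to\bigl(\Gamma_\R(s+1)/\Gamma_\R(2)\bigr)^n\,\one(a)$, locally uniformly in $a$ and $s$.
\item $O(a,\phi_m,1)=m(0)\one(a)$ and $SO(a,k_m^0)=\binom np m(0)\one(a)$.
\item $SO(a,k_m^1)=-\binom{n-2}{p-1}\,\partial_sO(a,\phi_{\lambda m},1)$.
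\end{enumerate}
\end{thm}

\begin{proof}[Proof of (1) and of the first identity in (2)]
If $a$ is not elliptic, the orbital integral vanishes for small $R$ by (M1). If $a$ is elliptic, take $g=\mathrm{diag}(g_j)$ unitary and $u=(1,\dots,1)$. The equations of $g^{-1}Y_H$ inside $Y_H$ are $y_{jk}\Im(g_j\bar g_k)=0$ for $j<k$. So the intersection is transverse and consists of the diagonal matrices. Its sign is $\prod_{j<k}\sgn\Im(g_j\bar g_k)$, which equals $\eta(P(g,u))$ up to a constant sign. The integral of $\cE(u)(\det y)^{(s-1)/2}$ over the diagonal matrices is $\Gamma_\R(s+1)^n$. Now (1) follows from \eqref{eq:form} and (M2), for a suitable sign of $c$.

By \eqref{eq:stokes}, $O(a,\phi_m,1)$ depends only on $m(0)$. It therefore equals $m(0)O(a,\phi_{m_R},1)$, and we let $R\to0$.
\end{proof}

The remaining assertions are proved in \S\ref{ss:archproof}.

\subsection{A rigidity lemma}

The regular polynomials are parametrized by the regular elements of the tori $T_r=(\CC^\times)^r\times\UU(1)^{n-2r}$, modulo finite Weyl groups $W_r$. An element of $T_r$ has eigenvalues
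\[
z_1,\ 1/\bar z_1,\ \dots,\ z_r,\ 1/\bar z_r,\ x_{2r+1},\ \dots,\ x_n .
\]
Put $t_i=\log|z_i|$, and let $D'$ be the Vandermonde product of $x_{2r+1},\dots,x_n$. We write a unitary character of $T_r$ as $\chi=(j,\nu)$, where $j$ is a character of the maximal compact subgroup $T_r^c$ and $\nu\in\R^r$ is dual to $t$.

For $l\in\Z^n$, let $\Theta_l$ be the stable discrete series character of the quasi-split unitary group, with the sign chosen so that $\Theta_l=D^{-1}\sum_{w\in\mathfrak S_n}\sgn(w)x^{wl}$ on $T_0$. It is zero if $l$ has a repeated entry. On the half $t<0$ of $T_1$, where $x_1=z$ and $x_2=1/\bar z$, Harish-Chandra's formula \cite[\S\S3--4]{GKM} reads
\begin{equation}\label{eq:HC}
\Theta_l=2D^{-1}\sum_{(wl)_1>(wl)_2}\sgn(w)\,x^{wl}.
\end{equation}
For a character $\chi$ of $T_r$, define $\Theta_\chi$ by parabolic induction from the product of $(\CC^\times)^r$ with the unitary group in $n-2r$ variables. We view $\Theta_\chi$ as a function of $a$. It vanishes on $T_{r'}$ for $r'<r$, and $|D|\Theta_\chi$ is bounded.

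By \cite{Sh}, the function $\Theta_\chi$ on $\UU(p,q)$ is, up to sign, a sum of characters induced from $(\CC^\times)^r\times\UU(p-r,q-r)$. It is zero if $r>\min(p,q)$. The operator $-\Omega$ acts on it by a scalar
\[
\lambda(j,\nu)=\lambda(j,0)+|\nu|^2/2,\qquad\text{where }\lambda(j,0)\to-\infty\text{ as }j\to\infty .
\]

For a function $O$ of regular $a$ such that $|D|O$ is integrable on each $T_r$, put
\[
\widehat O(\chi)=\sum_r|W_r|^{-1}\int_{T_r}|D|^2\,O\,\Theta_\chi,\qquad O^\flat=|D|\,\frac{|D'|}{D'}\,O .
\]
If $O=SO(\cdot,f)$, then $\widehat O(\chi)=\int f\Theta_\chi$ by the Weyl integration formula. The formula for induced characters shows the following.
\begin{enumerate}
\item[(F)] If $O$ vanishes on $T_{r'}$ for all $r'>r$, then the restriction of $\widehat O$ to the characters of $T_r$ is a nonzero constant times the Fourier transform of $O^\flat|_{T_r}$.
\end{enumerate}
In particular $\widehat O$ determines $O$, by descending induction on $r$.

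\begin{defn}
A linear family $(O_m)_{m\in\fM}$ of such functions is \emph{special} if $\widehat O_m(\chi)=m(\lambda(\chi))\,c(\chi)$ for a function $c$ with the following properties:
\begin{enumerate}
\item[(a)] $c$ vanishes on the characters of $T_r$ for $r\geq2$;
\item[(b)] $c(j,\nu)=c(j)$ is independent of $\nu$;
\item[(c)] $c(j,\cdot)=0$ for all but finitely many $j$.
\end{enumerate}
\end{defn}

\begin{lemma}\label{lem:rigid}
Let $(O_m)$ be special, and suppose that $O_{m_R}\to0$ as $R\to0$ in the sense of distributions on the regular part of $T_0$. Then $O_m=0$ for all $m$.
\end{lemma}

\begin{proof}
By (a) and (F), $O_m$ vanishes on $T_r$ for $r\geq2$. On $T_1$, the function $O^\flat_{m_R}$ is a constant times the finite sum $\sum_jc(j)\,j^{-1}\rho_{R,j}(t)$, where $\rho_{R,j}$ is the inverse Fourier transform of $\nu\mapsto m_R(\lambda(j,\nu))$. The functions $\rho_{R,j}$ are even and bounded in $L^1$ for $R\le1$, and they converge to the Dirac mass.

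On the half $t<0$ of $T_1$, the phase of $D/D'$ is $\pm(z/|z|)^{n-1}x_3\cdots x_n$, which is a character of $T_1^c$ up to sign. So by \eqref{eq:HC}, the contribution of $T_1$ to $\widehat O_{m_R}(l)$ is bounded uniformly in $l$ and $R\le1$. As $R\to0$ it converges to
\[
\sum_{w\in\mathfrak S_n}\sgn(w)\,\sgn\bigl((wl)_1-(wl)_2\bigr)\,b(wl).
\]
Here $b(l)$ is a nonzero constant times the value of $c$ at a fixed translate of $l|_{T_1^c}$. The function $b$ is invariant under translation by $\alpha=(1,-1,0,\dots,0)$, is supported on finitely many cosets of $\Z\alpha$, and is antisymmetric in $l_3,\dots,l_n$.

We now know the limits of all Fourier coefficients of $O^\flat_{m_R}|_{T_0}$. By (c), this function converges, as a distribution on all of $T_0$, to a trigonometric polynomial plus a nonzero multiple of the antisymmetrization of
\[
B=\sum_l\sgn(l_1-l_2)\,b(l)\,x^{-l}.
\]
Let $B_0=\sum b(l)x^{-l}$, summed over representatives of $\Z^n/\Z\alpha$. Away from the wall $x_1=x_2$, summing geometric series shows that $B$ is $2B_0/(1-x_2/x_1)$ plus a trigonometric polynomial.

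Suppose that $b\neq0$. Then $B_0$ is not identically zero on the wall, so $B$ has a pole there. Since $B$ is antisymmetric under $\mathfrak S_2\times\mathfrak S_{n-2}$, and its other translates are regular at a general point of the wall, the pole survives antisymmetrization. This contradicts the hypothesis, so $b=0$. The remaining trigonometric polynomial vanishes on the regular set, and hence $c=0$.
\end{proof}

\subsection{The two families are special}

\begin{lemma}\label{lem:unitary}
The families $SO(\cdot,k^0_m)$ and $SO(\cdot,k^1_m)$ are special. On the regular part of $T_0$, as $R\to0$,
\[
SO(\cdot,k^0_{m_R})\to\binom np,\qquad SO(\cdot,k^1_{m_R})\to\binom{n-2}{p-1}U .
\]
\end{lemma}

\begin{proof}
Let $K_\infty=\UU(p)\times\UU(q)$. If $-\Omega$ acts on $\pi$ by $\lambda$, then $\tr\pi(k_m^i)$ is $m(\lambda)$ times the supertrace of $(\LL\Lambda)^i$ on $(\pi\otimes\wedge^*\fp^*)^{K_\infty}$. If $\pi$ is unitary and this space is nonzero, then $\lambda\geq0$. For an induced representation, Frobenius reciprocity shows that the supertrace is independent of $\nu$. This gives (b), and taking $\nu=0$ gives (c).

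Let $\alpha$ and $\beta$ run over the roots in $\fp^+$. For $\gamma\in T_0$ we have
\[
\str(\gamma\mid\wedge^*\fp^*)=\prod_\beta|1-\beta(\gamma)|^2,\qquad
\str(\LL\Lambda\gamma\mid\wedge^*\fp^*)=\sum_\alpha\prod_{\beta\neq\alpha}|1-\beta(\gamma)|^2 .
\]
The intersection of $K_\infty$ with $(\CC^\times)^r\times\UU(p-r,q-r)$ is connected, and $r$ of the roots $\beta$ are trivial on its maximal torus. For $r\ge2$ both virtual characters therefore vanish on this intersection, which gives (a).

A regular $\gamma\in T_0$ has one fixed point in the symmetric domain. By (M2), the orbital integral of $k^i_{m_R}$ at $\gamma$ converges locally uniformly to $\str((\LL\Lambda)^i\gamma)/\prod_\beta|1-\beta(\gamma)|^2$. This equals $1$ for $i=0$ and $\sum_\alpha|1-\alpha(\gamma)|^{-2}$ for $i=1$. The classes in a stable class correspond to the subsets $I\subset\{1,\dots,n\}$ of size $p$, and the roots in $\fp^+$ are the $x_i/x_j$ with $i\in I$ and $j\notin I$. Each ordered pair $(i,j)$ occurs for $\binom{n-2}{p-1}$ subsets.
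\end{proof}

\begin{lemma}\label{lem:linear}
The family $O_m=O(\cdot,\psi_m,1)$ is special. As $R\to0$, we have $O_{m_R}\to-U$ as distributions on the regular part of $T_0$.
\end{lemma}

\begin{proof}
By \eqref{eq:stokes}, $O_m=-\partial_sO(\cdot,\Omega\phi_m,1)$. The limit follows from Lemma~\ref{lem:radial} and Theorem~\ref{thm:arch}(1). We show in four steps that the family is special.

\emph{Step 1: estimates.} Let $\cS_r\subset\cS$ be the set of regular elements of type $T_r$. At $s=1$, the integral over $F_a^\times$ in $O(a,\phi,1)$ is an integral over $u\in\R^n$. So the Weyl integration formula for $\cS$ gives, for $i=1,2$,
\begin{equation}\label{eq:weyl}
\int_{T_r}|D|^i\,|O(\cdot,\phi,1)|\leq C\int_{\cS_r\times\R^n}|D|^{i-2}\,|\phi|\,dx\,du .
\end{equation}
The function $|D|^{-1}$ is locally integrable on $\cS$, by the Cayley transform and Harish-Chandra's theorem for $\mathfrak{gl}_n(\R)$. It is semialgebraic, so its integral over $\{\|x\|\leq A\}$ grows at most polynomially in $A$ \cite{CLR}.

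By (M1), $\psi_{m_R}$ is supported on the elements $x=k^{-1}e^{Z}\bar k$ with $k$ unitary, $Z$ Hermitian and purely imaginary, and $\|Z\|\le CR$. Also, $\int|\psi_{m_R}|\,du$ is $O(R^{-N-1})$ for $R\le1$ and $O(e^{CR})$ for $R\geq1$. Hence
\begin{equation}\label{eq:L1}
\int_{T_r}|D|\,|O_{m_R}|=O(R^{-N-1})\quad(R\leq1),\qquad \int_{T_r}|D|\,|O_{m_R}|=O(e^{CR})\quad(R\geq1).
\end{equation}

Let $R\leq1$. The symmetric unitary matrix $x_0=k^{-1}\bar k$ is normal, so its eigenvalues can be matched with those of $x$ to within $O(R)$. If $x\in\cS_r$, then $x_0$ has $r$ disjoint pairs of eigenvalues at distance $O(R)$. The eigenvalues of $x_0$ have joint density proportional to $|D|$, so these $k$ have measure $O(R^{2r})$. The matrices $Z$ have measure $O(R^N)$. Therefore
\begin{equation}\label{eq:L2}
\int_{T_r}|D|^2\,|O_{m_R}|=O(R^{2r-1}).
\end{equation}

\emph{Step 2: the function $c$.} Write $\widehat\phi$ for the transform of $O(\cdot,\phi,1)$. We claim that $\widehat{\Omega\phi}(\chi)=-\lambda(\chi)\widehat\phi(\chi)$. By \eqref{eq:weyl}, both sides are continuous in the Schwartz topology. So by Lemma~\ref{lem:transfer}(2) we may assume that $O(\cdot,\phi,1)=\sum SO(\cdot,f_V)$. The potential in Lemma~\ref{lem:radial} vanishes at $s=1$, so $O(\cdot,\Omega\phi,1)=\sum SO(\cdot,\Omega f_V)$. The claim follows because $\Theta_\chi$ is an eigendistribution on each $\UU(V)$.

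Consequently the even function $t\mapsto\widehat O_{m\cos(t\sqrt\lambda)}(\chi)$ satisfies $y''=-\lambda(\chi)y$, and so equals $\cos(t\sqrt{\lambda(\chi)})\,\widehat O_m(\chi)$. Integrating over $t$ gives
\[
m'(\lambda(\chi))\,\widehat O_m(\chi)=\widehat O_{mm'}(\chi)=m(\lambda(\chi))\,\widehat O_{m'}(\chi)
\]
for all $m,m'\in\fM$. Thus $\widehat O_m=m(\lambda)c$ for some function $c$. Since each $O_m$ has bounded support, $c(j,\nu)$ is entire in $\nu$.

\emph{Step 3: property (c).} For $\lambda<0$ we have $m_R(\lambda)\gg e^{R\sqrt{-\lambda}/2}$. Letting $R\to\infty$ in \eqref{eq:L1} shows that $c(\chi)=0$ whenever $\lambda(\chi)<-4C^2$. For all but finitely many $j$, this inequality holds for all $\nu$ near $0$. For those $j$ we get $c(j,\cdot)=0$.

\emph{Step 4: properties (a) and (b).} Let $r$ be maximal such that $c\neq0$ on the characters of $T_r$, and suppose that $r\geq1$. By (F) and Step 3, $O^\flat_{m_R}|_{T_r}$ is a finite sum $\sum_jj^{-1}F_{R,j}(t)$. Each $F_{R,j}$ is supported in $|t|\leq CR$, and its Fourier transform is a constant times $m_R(\lambda(j,\nu))\,c(j,\nu)$.

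For complex $\nu$, take $R$ to be a small constant divided by $1+|\nu|$. Then \eqref{eq:L1} gives $c(j,\nu)=O((1+|\nu|)^{N+1})$. So $c(j,\cdot)$ is a polynomial. Choose $j$ for which it is nonzero, and let $c_e$ be its top homogeneous part, of degree $e$.

On a small open subset of $T_r^c$ in general position we have $|D|\gg|t_1\cdots t_r|$. The finitely many characters $j$ are linearly independent on this subset. Hence \eqref{eq:L2} gives $\int|t_1\cdots t_rF_{R,j}|\,dt=O(R^{2r-1})$. Taking the Fourier transform and replacing $\nu$ by $\nu/R$, we obtain
\[
\partial_{\nu_1}\cdots\partial_{\nu_r}\Bigl(m_1\bigl(R^2\lambda(j,0)+|\nu|^2/2\bigr)\,R^ec(j,\nu/R)\Bigr)=O(R^{e+r-1}).
\]
As $R\to0$, the left side converges to $\partial_{\nu_1}\cdots\partial_{\nu_r}$ applied to the nonzero Schwartz function $m_1(|\nu|^2/2)\,c_e(\nu)$. This limit is not zero. Therefore $e+r\leq1$, which means that $r=1$ and $e=0$.
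\end{proof}

\subsection{Proof of the comparison}\label{ss:archproof}

\begin{proof}[End of the proof of Theorem~\ref{thm:arch}]
For $k_m^0$, the number $c(\chi)$ is the Euler characteristic of a complex whose Laplacian is $\lambda(\chi)$, so it vanishes unless $\lambda(\chi)=0$. By (b), it then vanishes on $T_1$. Thus $SO(\cdot,k_m^0)$ is supported on $T_0$ and depends only on $m(0)$. The limit in Lemma~\ref{lem:unitary} completes the proof of (2).

By Lemmas~\ref{lem:unitary} and~\ref{lem:linear}, the family $SO(\cdot,k^1_m)+\binom{n-2}{p-1}O(\cdot,\psi_m,1)$ satisfies the hypotheses of Lemma~\ref{lem:rigid}. It is continuous on the regular set, so it vanishes identically. By \eqref{eq:stokes}, this is (3).
\end{proof}

\section{The relative trace formula}\label{s:rtf}

In this section we return to the number field and compute the two limits of the relative trace $J_R(s)$.

\subsection{Definition and geometric expansion}

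Let $\phi_{\rm fin}=\otimes_{v<\infty}\phi_v$ be a $\Qb$-valued test function that is basic at almost all places. We call it \emph{admissible} if $\phi_{v_0}$ is cuspidal in the variable $x$ and $\phi_{v_1}$ is supported on cyclic pairs with $x$ regular. For archimedean test functions $\phi_v$, put $\phi=\phi_{\rm fin}\otimes\bigotimes_{v\mid\infty}\phi_v$ and
\[
\Sigma\phi(g,u)=\sum_{\gamma\in H(F)\backslash G'(F)}\phi(\gamma g,u),\qquad
J(\phi,s)=\int_{H(F)\backslash H(\A)}\ \sum_{0\ne u\in F^n}\Sigma\phi(h,uh)\,\eta(h)^n|\det h|^s\,dh .
\]
We take $dh=C_0\prod dh_v$ with $C_0=2(2\pi)^{-n\dg}$.

As a function of $g\in\R_{>0}G'(F)\backslash G'(\A)$, the sum $\Sigma\phi$ is cuspidal and has uniform moderate growth. So it decreases rapidly, together with its derivatives. The number $J(\phi,s)$ is its integral against a mirabolic Eisenstein series. It converges for $\Re s>1$ and continues meromorphically. For regular $a$, put
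\begin{equation}\label{eq:n}
\nn(a,s)=C_0\prod_{v<\infty}O(a,\phi_v,s)=C_0\,L^S(s,\eta_a)\prod_{v\in S}O(a,\phi_v,s),
\end{equation}
where $S$ is a sufficiently large set of finite places.

\begin{lemma}\label{lem:geom}
The functions $J(\phi,s)$ and $\nn(a,s)$ are holomorphic at $s=1$, and
\[
J(\phi,s)=\sum_a\nn(a,s)\prod_{v\mid\infty}O(a,\phi_v,s).
\]
The sum is over a finite set of regular $a$, determined by the support of $\phi$.
\end{lemma}

\begin{proof}
By the condition at $v_1$, only cyclic pairs with regular characteristic polynomial contribute. These polynomials lie in a compact set of adelic points, so there are finitely many. Unfolding the free orbits for $\Re s>1$ gives the expansion.

Every cuspidal $\Pi$ that occurs in $\Sigma\phi$ has a nonzero $(H,\eta^{n-1})$-period. By \cite{Fl1,FZ}, a nonzero $(H,\eta^i)$-period forces a pole of $L^S(s,\Pi,\As^{(-1)^i})$ at $s=1$. The product of the two Asai $L$-functions is $L^S(s,\Pi\times\Pi^c)$, which has at most a simple pole. Hence the $(H,\eta^n)$-period vanishes on $\Pi$. The residue of the Eisenstein series is constant, so $J(\phi,s)$ is holomorphic at $s=1$.

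Given $a$, choose the archimedean $\phi_v$ with $O(a,\phi_v,1)\ne0$ and with supports so small that no other polynomial contributes. The expansion then shows that $\nn(a,s)$ is holomorphic at $s=1$.
\end{proof}

Put $\nn(a)=\nn(a,1)$. Let $\phi_R$ be the test function with $\phi_v=\phi_{m_R}$ at every real place, and put $J_R(s)=J(\phi_R,s)$. Call $a$ \emph{totally elliptic} if it is elliptic at every real place. By Theorem~\ref{thm:arch}, the value $J_R(1)$ is independent of $R$, and
\begin{equation}\label{eq:J0}
J_0(s):=\lim_{R\to0}J_R(s)=\left(\frac{\Gamma_\R(s+1)}{\Gamma_\R(2)}\right)^{n\dg}\sum_{a\text{ totally elliptic}}\nn(a,s)
\end{equation}
uniformly near $s=1$.

If $a$ is totally elliptic, then $E_a$ is a product of CM fields, so $C_0L(1,\eta_a)\in\Qb^\times$ by the class number formula. From \eqref{eq:alg} and \eqref{eq:n} we get $J_0(1)\in\Qb$ and
\begin{equation}\label{eq:J0'}
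J_0'(1)\equiv\sum_{a\text{ totally elliptic}}\nn(a)\left(\ell(\eta_a)+n\dg\frac{\Gamma_\R'(2)}{\Gamma_\R(2)}\right).
\end{equation}

\subsection{The cohomological limit}

\begin{prop}\label{prop:spec}
As $R\to\infty$, the function $J_R(s)$ converges uniformly near $s=1$ to a finite sum $J_\infty(s)=\sum_{\Pi\in\cP}J_\Pi(s)$. There is a function $Z(s)$, depending only on $n$, such that $Z(1)\neq0$ and
\[
J_\Pi'(1)\equiv J_\Pi(1)\left(\ell(\Pi,\Ad)+\ell(\eta)+\dg\frac{Z'(1)}{Z(1)}\right).
\]
\end{prop}

\begin{proof}
\emph{The limit.} The function $\Sigma\phi_R$ is a fixed linear image of a cuspidal differential form, namely the sum of the translates of $\phi_{\rm fin}\otimes\bigotimes_v\delta_{m_R}$. Since $m(\square)\delta_{m'}=m'(\square)\delta_m$, its $\Pi$-component is $\prod_vm_R(\lambda_v)\cdot\Xi_\Pi$, with $\Xi_\Pi$ independent of $R$. Here $\lambda_v$ is the Laplace eigenvalue of $\Pi_v$, and $\lambda_v\geq0$ whenever $\Xi_\Pi\ne0$.

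By (M1), the $L^2$-norm of $\Sigma\phi_R$ grows at most like a power of $1/R$ as $R\to0$. So the sum of $\|\Xi_\Pi\|^2$ over $\sum_v\lambda_v\leq A$ grows at most polynomially in $A$. As $R\to\infty$, it follows that $\Sigma\phi_R$ converges in every Sobolev norm to the sum of those $\Xi_\Pi$ for which all $\lambda_v=0$. For cusp forms, this implies convergence in the space of rapidly decreasing functions.

The surviving $\Pi$ are cohomological \cite[Chapter~II]{BW}, so they lie in $\cP$ and are finite in number. There is only one generic unitary representation $\Pi_0$ of $\GL_n(\CC)$ with cohomology for trivial coefficients, and its cohomology in degree $N$ is a line \cite[Lemme~3.14]{Cl}. Hence $\Xi_\Pi=\Xi_0^{\otimes\dg}\otimes\Xi_{\Pi,\rm fin}$, where $\Xi_0$ depends only on $n$.

\emph{Factorization.} The map $\phi_{\rm fin}\mapsto\Xi_{\Pi,\rm fin}$ is $G'(\A_f)$-equivariant in $g$ and is the identity in $u$. The representation $\Pi_f$ is defined over $\Qb$ \cite{Cl}, and the local $(H,\eta^{n-1})$-equivariant functionals are unique up to scalars \cite{Fl2}. So this map is a complex multiple of a product of local maps defined over $\Qb$. Flicker's unfolding \cite{Fl1} now gives
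\[
J_\Pi(s)=c(\Pi)\,A^{s-1}Z(s)^{\dg}\,L^S(s,\Pi,\As^{(-1)^n})\prod_{v\in S}Z_v(\phi_v,s),
\]
with $c(\Pi)$ independent of the $\phi_v$. Here $Z(s)$ is the local zeta integral of $\Xi_0$ for a fixed character of $\CC/\R$. The factor $A^{s-1}$, with $A^2\in\Q_{>0}$, accounts for the change to the components of a global character.

Each $Z_v(\phi_v,s)$ lies in $\Qb(q_v^{-s})$. All the local integrals converge near $s=1$, and $Z_v(\cdot,1)$ is not identically zero. At a split place, $Z_v$ is a Rankin--Selberg integral for a representation and its dual. There $Z_v(\phi_v,1)$ is a nonzero multiple of the trace of $\int\phi_v\,du$ in that representation.

\emph{Nonvanishing of $Z(1)$.} By weak approximation, there is a totally elliptic $a$ at which some cuspidal function at $v_0$ has a nonzero orbital integral. Choose $\phi_{\rm fin}$ admissible with $\nn(a)\neq0$, and with support at $v_1$ so small that no other totally elliptic polynomial contributes. Then $J_\infty(1)=J_0(1)\neq0$, which forces $Z(1)\ne0$.

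\emph{Algebraicity.} Since $Z_v'(\phi_v,1)\in\Log$, it remains to show that the number $c(\Pi)Z(1)^{\dg}L^S(1,\Pi,\As^{(-1)^n})$ is algebraic. We may assume that $\Pi$ is supercuspidal above $v_0$, since otherwise $J_\Pi=0$. Characters are locally integrable, so they are not identically zero on the regular set. We can therefore choose an admissible $\phi_{\rm fin}$ with $Z_v(\phi_v,1)\neq0$ for all $v\in S$.

A cuspidal representation of $\GL_n(\A_E)$ is determined by its components at almost all split places \cite{Ra}. So a $\Qb$-valued spherical Hecke operator at split places outside $S$ separates $\Pi$ from the other terms of $J_\infty$. After applying it we have $J_\Pi(1)=J_\infty(1)=J_0(1)\in\Qb$, as required.
\end{proof}

\section{Diagonal cycle and intersection number}\label{s:int}

In this section we compute the two parts of $I(f)$ and prove the main result. By linearity we may take $f=\otimes f_v$. By Lemma~\ref{lem:transfer}, we can fix an admissible $\phi_{\rm fin}$ that matches $f$ at every finite place.

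\subsection{The Shimura variety}\label{ss:model}

We use the PEL model of \cite{RSZ}. Fix a CM type $\Phi_0$ of $E$ and a polarized abelian variety $A_0$ of this type, defined over a Galois number field $k\subset\CC$ containing $E$. Then $X/k$ classifies polarized abelian varieties $A$ with $E$-action, up to isogeny, together with a $K$-orbit of isometries $V(\A_f)\cong\mathrm{Hom}_E(\widehat VA_0,\widehat VA)$. The Lie algebra of $A$ is required to have multiplicities $(p_v,q_v)$ at $(\varphi,\bar\varphi)$, where $\varphi\in\Phi_0$ lies above $v$.

For each $\sigma:k\to\CC$, the manifold $X_\sigma$ is the Shimura variety of level $K$ of an anisotropic Hermitian space $V^\sigma$. This space agrees with $V$ at the finite places. Its unordered signatures are those of $V$, permuted by $\sigma$.

Let $\omega_{A,\varphi}$ be the eigenspaces of invariant differentials on $A$. The Kodaira--Spencer map gives
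\begin{equation}\label{eq:KS}
\omega^{n}\cong\bigotimes_{\varphi\in\Phi_0}(\det\omega_{A,\varphi})^{q_v}\otimes(\det\omega_{A,\bar\varphi})^{p_v},
\end{equation}
and the polarization defines the Hodge metric on the right side. The Killing form of $\mathfrak{su}(p,q)$ is $2n\tr(XY)$, so the K\"ahler metric of \S\ref{s:arch} is Einstein with constant $-n$. Therefore multiplication by $c_1(\omega)$ is the operator $\LL/2\pi$.

The points of $T_f\cdot\Delta$ are points $A$ together with a unitary self-isogeny $\gamma$, weighted by the value of $f$ at $\gamma$. By the condition at $v_1$, the characteristic polynomial $a$ of $\gamma$ is regular. So the intersection is transverse. Let $g_f$ be the Green current of $\widehat T_f$. The product of its curvature with $\mathrm{pr}_1^*c_1(\omega)$ is harmonic, and so pairs to zero with the Green current of $\Delta$. The formula for the $*$-product \cite{GS,BGS} thus reduces to
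\begin{equation}\label{eq:split}
I(f)\equiv\hh(T_f\cdot\Delta)+I_\infty(f),\qquad
I_\infty(f)=\frac1{[k:\Q]}\sum_\sigma\frac12\int_{X_\sigma}\Delta^*g_f\wedge c_1(\omega).
\end{equation}
Here $\hh$ is the sum of the absolute heights for $\omega$ of the geometric points, counted with multiplicity. Modulo $\Log$, the height of a point is the average of $-\log\|\theta\|$ over its conjugates, for any algebraic generator $\theta$ of the fiber of $\omega$. In particular it is an isogeny invariant.

\subsection{Fixed points and their heights}

Suppose that $E_a$ is a field. A fixed point with characteristic polynomial $a$ then has complex multiplication by $E_a$, so $a$ is totally elliptic. Its CM type $\Psi$ has exactly $p_v$ elements above each $\varphi\in\Phi_0$. There are $\dim V_\mu$ such types, which we call the types of signature $\mu$.

\begin{lemma}\label{lem:count}
Let $a$ be regular.
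\begin{enumerate}
\item If $E_a$ is a field, then $a$ contributes $\nn(a)\prod_{v\mid\infty}SO(a,f_v)$ to the trace formula of $\UU(V^\sigma)$ for the function $f\otimes\bigotimes_{v\mid\infty}f_v$. If $a$ is also totally elliptic, then for each $\Psi$ of signature $\mu$ the fixed points with invariants $(a,\Psi)$ have total multiplicity $\nn(a)$.
\item If $E_a$ is not a field, then $f$ has zero orbital integral on every rational class with polynomial $a$. If $a$ is also elliptic at some real place, then $\nn(a)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) An adelic conjugacy class is given by an idele $\xi$ of $F_a$, modulo norms, such that $V_{\xi_v}\cong V^\sigma_v$ for all $v$. Since $\mathrm{disc}\,V_\xi=\Nm_{F_a/F}(\xi)\,\mathrm{disc}\,V_1$, we have $\eta_a(\xi)=1$. By class field theory and the Hasse principle for Hermitian forms, each adelic class therefore contains exactly one rational class.

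The torus $T_a$ has Tamagawa number $2$. With our measures, its volume times the product of the $SO(a,f_v)$ over the finite places is $C_0L^S(1,\eta_a)\prod_{v\in S}SO(a,f_v)=\nn(a)$. This gives the first assertion.

A totally elliptic $\gamma$ has one fixed point in the symmetric domain, and the CM type of that point records the signs of $\xi$ at the real places. Fixing these signs and summing over the classes at the finite places gives the second assertion.

(2) Since $V^\sigma$ is anisotropic, a rational class can exist only if $F_a$ is not a field. It is then not elliptic at $v_0$, so the orbital integral of the cuspidal function $f_{v_0}$ vanishes. If $a$ is elliptic at a real place, no factor of $F_a$ contains $E$. Then $F_a$ is not a field, $L(s,\eta_a)$ is holomorphic at $s=1$, and the factor at $v_0$ in \eqref{eq:n} vanishes.
\end{proof}

\begin{prop}\label{prop:height}
There is an absolute constant $c_0$ such that
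\[
\hh(T_f\cdot\Delta)\equiv\epsilon_\mu\sum_{a\text{ totally elliptic}}\nn(a)\left(\frac{\ell(\eta_a)-\ell(\eta)}{\dg}+(n-1)c_0\right).
\]
\end{prop}

\begin{proof}
Let $M/M^+$ be a CM extension, $\Psi$ a CM type of $M$, and $\tau\in\Psi$. Let $\hh(\Psi,\tau)$ be the height, modulo $\Log$, of the $\tau$-eigenline of differentials on a polarized abelian variety of type $\Psi$. Define a function on $\mathrm{Gal}(\Qb/\Q)$ by $b_{\Psi,\tau}(g)=\mathbf 1_\Psi(g\tau)-\frac12$. Write $b^0$ for the average of a function $b$ under conjugation.

By \cite[Th\'eor\`eme~0.3]{Co}, there are a linear form $\hgt$ on odd class functions and an absolute constant $c'$ such that
\[
\hh(\Psi,\tau)\equiv\hgt(b^0_{\Psi,\tau})+c'.
\]
Indeed, by the Riemann relations, the square of Colmez's period of a differential agrees in absolute value with the square of its Hodge norm, up to a power of $2\pi$ and an algebraic factor. His non-archimedean terms lie in $\Log$.

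Let $\chi_M$ be the character induced from $\eta_{M/M^+}$. The average of $\sum_{\tau\in\Psi}b_{\Psi,\tau}$ over all CM types is $\chi_M/2$. The average Faltings height is $-\frac12L'(0,\chi_M)/L(0,\chi_M)$, up to $\Log$ and a fixed multiple of $[M^+:\Q]$ \cite{AGHM,YZ}. With the functional equation, this gives
\begin{equation}\label{eq:colmez}
\hgt(\chi_M)\equiv\ell(\chi_M)+c''[M^+:\Q]
\end{equation}
for an absolute constant $c''$.

Now take $M=E_a$. By \eqref{eq:KS} and the relation $b_{\Psi,\bar\tau}=-b_{\Psi,\tau}$, a point of type $\Psi$ has height $\hgt(b_\Psi^0)+2dc'$ for $\omega^n$, where
\[
b_\Psi=\sum_{\varphi\in\Phi_0}\ \sum_{\tau\mid\varphi}\bigl(n\mathbf 1_\Psi(\tau)-p_v\bigr)\,b_{\Psi,\tau}.
\]
Choose $\Psi$ uniformly among the types of signature $\mu$. The mean of the summand at $g$ is $n$ times the covariance of $\mathbf 1_\Psi(\tau)$ and $\mathbf 1_\Psi(g\tau)$. This equals
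\[
\frac{p_vq_v}{n-1}\Bigl((\delta_{g\tau,\tau}-\delta_{g\tau,\bar\tau})-\frac1n(\delta_{g\varphi,\varphi}-\delta_{g\varphi,\bar\varphi})\Bigr).
\]
Under conjugation, the two inner brackets average to $\chi_{E_a}/(n\dg)$ and $\chi_E/\dg$. So the mean of $b^0_\Psi$ is
\[
\frac{d}{(n-1)\dg}\,(\chi_{E_a}-\chi_E).
\]
The proposition now follows from \eqref{eq:colmez}, \eqref{eq:eps} and Lemma~\ref{lem:count}, with $c_0=2c'+c''$.
\end{proof}

\subsection{The Green current}

\begin{prop}\label{prop:green}
We have the exact identity
\[
I_\infty(f)=\frac{\epsilon_\mu}{\dg}\bigl(J_\infty'(1)-J_0'(1)\bigr).
\]
\end{prop}

\begin{proof}
Identify currents on $X_\sigma\times X_\sigma$ with operators on forms. Then $dd^c=\frac i{2\pi}\partial\bar\partial$ becomes $\frac i{2\pi}[\partial,[\bar\partial,\cdot\,]]$. The K\"ahler identities give $[\partial,[\bar\partial,\Lambda]]=\frac i2\square$. Hence $g_f$ is the kernel of $4\pi\Lambda\square^{-1}T_f$, where $\square^{-1}$ is taken to be zero on harmonic forms. Its wave front set is conormal to $T_f$, and so is transverse to the diagonal.

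Decompose $\square$, $\LL$ and $\Lambda$ as sums over the real places. By (M2),
\[
\frac12\int_{X_\sigma}\Delta^*g_f\wedge c_1(\omega)=\lim_{R\to0}\str\Bigl(\LL\Lambda\,\square^{-1}\,T_f\prod_vm_R(\square_v)\Bigr).
\]
The terms $\LL_v\Lambda_{v'}$ with $v\neq v'$ change the multidegree, so they have trace zero. For $v'\ne v$, the odd operator $d_{v'}+d_{v'}^*$ commutes with $\LL_v\Lambda_vT_f$. So joint eigenspaces with $\square_{v'}\neq0$ do not contribute to the term $\LL_v\Lambda_v$.

Let $b_{\sigma,v}(\lambda)$ be the supertrace of $\LL_v\Lambda_vT_f$ on the space where $\square_v=\lambda$ and $\square_{v'}=0$ for all $v'\neq v$. Put $b=[k:\Q]^{-1}\sum_{\sigma,v}b_{\sigma,v}$. By Weyl's law, $\sum_{\lambda\le A}|b(\lambda)|$ grows at most polynomially in $A$. We have shown that
\begin{equation}\label{eq:Iinf}
I_\infty(f)=\lim_{R\to0}\sum_{\lambda>0}b(\lambda)\,m_R(\lambda)/\lambda .
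\end{equation}

For $m\in\fM$, apply the trace formula with $k_m^1$ at $v$ and $k^0_{m_1}$ at the other real places. Since $F\ne\Q$, there is at least one other real place, and only polynomials that are elliptic there contribute. Lemma~\ref{lem:count} and Theorem~\ref{thm:arch} give
\[
\sum_{\lambda\geq0}b_{\sigma,v}(\lambda)\,m(\lambda)=-\binom{n-2}{p^\sigma_v-1}\prod_{v'\neq v}\binom n{p^\sigma_{v'}}\ \sum_a\nn(a)\,\partial_sO_v(a,\phi_{\lambda m},1).
\]
Here $p_v^\sigma$ refers to the signature of $V^\sigma$, and $a$ runs over the regular polynomials that are elliptic at all $v'\ne v$. The average over $\sigma$ of the product of binomial coefficients is $\epsilon_\mu/\dg$.

Take $m=(m_R-m_{R'})/\lambda$. By Lemma~\ref{lem:geom} and Theorem~\ref{thm:arch}(2), summing the last sum over $v$ gives $J_R'(1)-J_{R'}'(1)$, because the terms containing $\partial_s\nn(a,1)$ cancel. Therefore
\[
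b(0)\,m_1'(0)\,(R^2-R'^2)+\sum_{\lambda>0}b(\lambda)\,\frac{m_R(\lambda)-m_{R'}(\lambda)}\lambda=\frac{\epsilon_\mu}{\dg}\bigl(J'_{R'}(1)-J_R'(1)\bigr).
\]
Let $R'\to\infty$. The right side converges by Proposition~\ref{prop:spec}, and so does the sum over $\lambda>0$. Since $m_1'(0)<0$, this forces $b(0)=0$. Now let $R\to0$, and use \eqref{eq:J0} and \eqref{eq:Iinf}.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The Lefschetz formula and Lemma~\ref{lem:count} give
\[
\frac{\str(T_f\mid H^*(X(\CC),\CC))}{\dim V_\mu}=\sum_{a\text{ totally elliptic}}\nn(a)=J_0(1)=J_\infty(1)=\sum_{\Pi\in\cP}J_\Pi(1).
\]
This identity persists when we insert spherical Hecke operators at split places outside a large finite set. By linear independence of characters and \cite{Ra}, it follows that $J_\Pi(1)=t_\Pi(f)$ for every $\Pi\in\cP$.

Substitute Propositions~\ref{prop:height} and~\ref{prop:green} into \eqref{eq:split}, and evaluate $J_0'(1)$ and $J_\infty'(1)$ by \eqref{eq:J0'} and Proposition~\ref{prop:spec}. The terms $\ell(\eta_a)$ cancel, and so do the terms $\ell(\eta)$. What remains is
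\[
I(f)\equiv\epsilon_\mu\sum_{\Pi\in\cP}t_\Pi(f)\left(\frac{\ell(\Pi,\Ad)}{\dg}+c_n\right),
\]
where
\begin{equation}\label{eq:cn}
c_n\equiv\frac{Z'(1)}{Z(1)}-n\,\frac{\Gamma_\R'(2)}{\Gamma_\R(2)}+(n-1)c_0 .
\end{equation}

As in the proof of Proposition~\ref{prop:spec}, there is an admissible $f$ with nonzero Lefschetz number, and we may take it to be real-valued. Conjugating the formula for this $f$ gives $c_n\equiv\bar c_n$. So $c_n$ can be taken real.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $\varpi$ be a uniformizer at $v_1$, and put $\gamma=\mathrm{diag}(\varpi^{n-1},\dots,\varpi,1)$. Let $\theta$ be the characteristic function of $K_{v_1}\gamma K_{v_1}$. For $i\geq1$, the power $\theta^i$ is supported on $K_{v_1}\gamma^iK_{v_1}$. The elements of this set have eigenvalues of distinct valuations, so they are regular semisimple.

The element $\theta$ is invertible in the Iwahori--Hecke algebra. By the Cayley--Hamilton theorem, some polynomial $f_{v_1}$ in $\theta$ without constant term acts as the identity on $H^*(X(\CC),\Q)$.

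The Hecke algebra away from $v_1$ acts semisimply on this cohomology. So some $\Qb$-valued element $f^{v_1}$ acts as the projector onto $H^*[\pi]$. Since $\pi_{v_0}$ is supercuspidal, we may replace $f^{v_1}$ by its cuspidal part at $v_0$. Put $f=f_{v_1}\otimes f^{v_1}$ and $\Delta_\pi=T_f$. Both $f$ and $f*f$ are admissible and induce the projector.

Hecke correspondences preserve harmonic forms, so $\widehat T_f$ is the image of $\widehat\Delta$ under the Hecke operator acting on the second factor. The projection formula gives $\langle\widehat\Delta_\pi\cdot\widehat\Delta_{\pi^\vee}\cdot\widehat c_1(\omega)\rangle=I(f*f)$, and Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
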